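\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}\newcommand{\FF}{\mathbf F}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fq}{\mathfrak q}
\newcommand{\bj}{\mathbf j}\newcommand{\bh}{\mathbf h}\newcommand{\bw}{\mathbf w}
\newcommand{\Nm}{\mathrm N}\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Tr}{Tr}
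\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Reg}{Reg}\DeclareMathOperator{\Tam}{Tam}

\title[Heegner cycles and the Mazur--Tate pairing]
{Heegner cycles over real quadratic fields and the Mazur--Tate pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Darmon has conjectured a refinement of the Birch and Swinnerton-Dyer formula for an elliptic curve $E/\Q$ over a real quadratic field $F$, in which the $L$-function is replaced by a theta element made from closed geodesics on a modular curve. We prove its leading term formula, with the analytic order of the Tate--Shafarevich group, when $E$ and its twist by $F$ both have analytic rank one. The derivative of the theta element is an explicit multiple of the Mazur--Tate pairing of the two generators. This holds for every $F$ satisfying the Heegner hypothesis and every square-free conductor prime to the level and the discriminant, up to torsion bounded in terms of $E$ alone.
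\end{abstract}
\maketitle

\section{Introduction}

In \cite{Dar94}, Darmon attaches to an elliptic curve $E$ over $\Q$ and an order in a real quadratic field $F$ a group ring element whose coefficients are the periods of $E$ along closed geodesics, or \emph{Heegner cycles}. He conjectures, in the style of Mazur and Tate \cite{MT87}, that its leading term is given by a regulator of $E(F)$ built from a pairing with values in the class group of the order. In rank zero, Waldspurger's formula (see \cite{Pop06}) reduces this to the classical Birch and Swinnerton-Dyer formula. In positive rank it asserts a relation between real geodesics and rational points, and to our knowledge the evidence for it has been numerical. The known results on conjectures of this type concern the field $\Q$ \cite{Ota18,BH25}, imaginary quadratic fields \cite{Dar92,CS26}, or zeros caused by primes of multiplicative reduction \cite{BG18}.

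Our aim is to prove the leading term formula in the first case of positive rank. Let $N$ be the conductor of $E$, let $f$ be its newform, and put $\Omega=\int_{E(\R)}|\omega_E|$ for a N\'eron differential $\omega_E$. For $\gamma\in H_1(X_0(N)(\C),\Z)$ set
\[[\gamma]=\Omega^{-1}\operatorname{Re}\int_\gamma 2\pi\sqrt{-1}f(z)\,dz\in\Q.\]
Let $F$ be a real quadratic field of discriminant $D$ such that
\begin{equation}\tag{Heeg}\label{Heeg}
\text{all primes dividing $N$ split in $F$,}
\end{equation}
and fix an ideal $\fn$ with $\cO_F/\fn\simeq\Z/N\Z$. Let $\psi_1$ be the trivial character and $\psi_2$ the quadratic character of $F$. Write $E_i$ for the twist of $E$ by $\psi_i$, so that $E_i(\Q)\subset E(F)$.

Let $c$ be a square-free positive integer prime to $ND$. Let $G_c$ and $C_c$ be the narrow and the ordinary class group of $\cO_c=\Z+c\cO_F$; we write $C_c$ additively. For $n\mid c$ and $\sigma\in G_c$, let $\gamma_n(\sigma)$ be the closed geodesic of discriminant $Dn^2$ attached to $\sigma$, taken with the multiplicity specified in \S\ref{SS:theta}. With the regularization of \cite{Dar92}, the \emph{theta elements} are
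\[\theta_{c,i}=\sum_{\sigma\in G_c}\ \sum_{n\mid c}\mu(n)\psi_i(n)[\gamma_n(\sigma)]\cdot\sigma\in\Q[G_c]\qquad(i=1,2).\]
The \emph{derivative} $\partial\colon\Z[G_c]\to C_c$ is the additive map extending the projection $G_c\to C_c$.

Consider the reduction map from $E(F)$ to the product of $E(\cO_F/c\cO_F)$ and the groups of rational components of the N\'eron model. Let $E(F)_c$ be its kernel and $J_c$ the order of its cokernel. Mazur and Tate define a pairing
\[\pair{\ }{\ }_c\colon E(F)_c\times E(F)\longrightarrow C_c.\]
Let $r$ be the rank of $E(F)$, and let $I$ be the augmentation ideal of the group ring of $G_c$ over a suitable subring of $\Q$. The discriminant of the pairing is an element $\Reg_c\in I^r/I^{r+1}$ (see \S\ref{SS:reg}). In our normalization, the conjecture states that
\begin{equation}\label{E:conj}
\theta_{c,1}\theta_{c,2}^*\equiv\#\Sha(E/F)\cdot J_c\cdot\Reg_c\pmod{I^{r+1}},
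\end{equation}
where $*$ is induced by $\sigma\mapsto\sigma^{-1}$. We compute the derivative of each of the two factors.

\begin{thma}
Suppose that $E$ has root number $-1$. There is a positive integer $B$, depending only on $E$, with the following property. For every $F$ satisfying \eqref{Heeg}, every $c$ as above and $i=1,2$, the element $B\theta_{c,i}$ lies in the augmentation ideal of $\Z[G_c]$. If $L'(E_1,1)L'(E_2,1)=0$, then $\partial(B\theta_{c,i})=0$. Otherwise
\[\partial(B\theta_{c,i})=\pair{B\kappa\, e_{c,i}P_i}{P_{3-i}}_c,\]
where
\begin{itemize}
\item $P_i$ is a generator of $E_i(\Q)$ modulo torsion,
\item $e_{c,i}=\prod_{q\mid c}\#E_i(\FF_q)$,
\item $\kappa$ is a rational number, independent of $c$ and $i$, such that $B\kappa$ is an integer divisible by the Tamagawa numbers of $E$ and
\[\kappa^2=\frac{\sqrt D\,L'(E_1,1)L'(E_2,1)}{4\,\Omega^2\,\hat h(P_1)\hat h(P_2)}.\]
\end{itemize}
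\end{thma}

Here $\hat h$ is the N\'eron--Tate height, normalized as in the Birch and Swinnerton-Dyer formula over $\Q$. The order of $\Sha(E/F)$ predicted by that formula over $F$ is
\begin{equation}\label{E:sha}
\Sha_{\rm an}=\kappa^2\,[E(F):\Z P_1+\Z P_2]^2/\Tam(E/F),
\end{equation}
where $\Tam$ denotes the product of the Tamagawa numbers.

\begin{corb}
Suppose that $L(E_1,s)$ and $L(E_2,s)$ have simple zeros at $s=1$. Then in $\Z[1/B][G_c]$ we have
\[\theta_{c,1}\theta_{c,2}^*\equiv\Sha_{\rm an}\cdot J_c\cdot\Reg_c\pmod{I^3}.\]
\end{corb}

\begin{Remark}\leavevmode
\begin{itemize}
\item In this case, therefore, \eqref{E:conj} over $\Z[1/B]$ follows from the classical Birch and Swinnerton-Dyer formula for the two rank one curves $E_1$ and $E_2$. A proof of the latter is announced in \cite{OAI26}; we do not use it.
\item We do not obtain the exact formula at the primes dividing $B$. In higher analytic rank we prove only that the first derivative is killed by $B$.
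\item The formula does not reduce to $0=0$. If $E$ has no complex multiplication, then for all large primes $p$ both sides in Theorem A have non-zero $p$-part for a positive density of prime conductors (Proposition \ref{P:nonzero}).
\end{itemize}
\end{Remark}

Let us describe the argument and its sources. We detect the class of a Heegner cycle by intersecting it with the Hecke translates of a modular symbol. For the symbol $\{0,\infty\}$, such intersection numbers are Fourier coefficients of the diagonal restriction of a Hilbert Eisenstein series of weight one \cite{DPV21}. Its $f$-component carries the factor $L(E,1)$, which is zero here. As in \cite{HY21}, a twist replaces this factor by a non-zero $L$-value. We twist by the character $\eta$ of an imaginary quadratic field $\Q(\sqrt{-d})$. The derivative of the intersection number along the class group then becomes a sum over primes $\ell$, and we show that its terms are the local Mazur--Tate symbols of two Heegner divisors of discriminants $-d$ and $-dD$ (Theorem \ref{T:GKZ}). The Gross--Zagier formula, applied to each divisor, gives the constant $\kappa$.

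For the real-valued height, the pairing of Heegner divisors of coprime discriminants was computed by Gross, Kohnen and Zagier \cite{GKZ87}. Bertolini and Darmon \cite[\S5]{BD04} conjectured a variant of their formula for the archimedean circle pairing of Mazur and Tate. We arrange the computation as a comparison of orbital sums, following \cite{Jac86,Zha12,HS19}. Two features are particular to our setting. The two discriminants have the common factor $d$, and allowing $d$ to share factors with $D$ is what makes $B$ independent of $F$. Secondly, at a prime $\ell\mid c$ the local symbol is not an intersection multiplicity. It depends on the leading $\ell$-adic digit of the difference of two canonical lifts, which we find with the period map of Gross and Hopkins \cite{GH94}.

Section 2 contains the definitions and fixes the auxiliary data. Section 3 evaluates the local orbital sums. The intersection number is expanded in Section 4 and the pairing of the Heegner divisors in Section 5. In Section 6 we compare the two and deduce the results above.

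\section{Theta elements and the Mazur--Tate pairing}

In this section we describe the Heegner cycles in terms of lattices and recall how the Mazur--Tate pairing is computed on a curve.

\subsection{Notation}
The letters $q$ and $\ell$ denote primes, and a subscript $q$ denotes completion. We write $\Nm$ for norms and reduced norms, and $v\mapsto\bar v$ for the conjugation of a quadratic algebra. Put $X=X_0(N)$ and fix a parametrization $\pi_E\colon X\to E$ with $\pi_E(\infty)=0$. Define $m_E\in\Q^\times$ by $\pi_E^*\omega_E=m_E\cdot2\pi\sqrt{-1}f(z)\,dz$. We assume throughout that $E$ has root number $-1$, so that the Fricke involution $w_N$ fixes $f$. Signs written $\pm$ do not depend on $F$, $c$, $i$ or the character $\lambda$ introduced below.

\subsection{Lattices and Hecke operators}
Let $V$ be a plane over $\Q$. Let $\cT_q(V)$ be the set of homothety classes of pairs of lattices $\Lambda\supset\Lambda'$ in $V_q$ with $\Lambda/\Lambda'\simeq\Z_q/N\Z_q$. For $q\nmid N$ this is the vertex set of the Bruhat--Tits tree. A \emph{cycle} is a formal, possibly infinite, integral combination of elements of $\cT_q(V)$. If the supports of two cycles $Z,Z'$ have finite intersection, $(Z,Z')$ denotes the sum of the products of their coefficients.

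For $q\nmid N$ let $T_q$ send a vertex to the sum of its neighbours, and for $q\mid N$ put $w_q(\Lambda,\Lambda')=(\Lambda',N\Lambda)$. These operators are self-adjoint and commute with $\mathrm{GL}(V_q)$. A \emph{monomial} is a finite product $h=\prod h_q$, where $h_q$ is a power of $T_q$ or $w_q$. If $\cT(V)$ is the restricted product of the $\cT_q(V)$ and $\mathfrak H(V)=\mathbf P(V_\C)\smallsetminus\mathbf P(V_\R)$, then
\[Y_0(N)(\C)=\mathrm{PGL}(V)\backslash(\mathfrak H(V)\times\cT(V)),\]
and the monomials induce the usual correspondences.

\subsection{Heegner cycles}\label{SS:theta}
Take $V=F$. Let $\bj$ be multiplication by $\sqrt D$ and let $T$ be the torus $F^\times/\Q^\times$. Let $\mathfrak g\subset\mathfrak H(F)$ be the union of the two geodesics, one in each half plane, that join the eigenlines of $\bj$. Orient both towards the eigenline with positive eigenvalue. Then $T(\R)$ acts simply transitively on $\mathfrak g$ and preserves the orientation. Fix one component $\mathfrak g^+$. If $\sigma\in G_c$ is represented by a finite idele $t$, then $\gamma_n(\sigma)$ is the image in $X(\C)$ of
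\[(\cO_{c,+}^\times\backslash\mathfrak g^+)\times\{t\cdot(\cO_n,\fn\cap\cO_n)\},\]
where $\cO_{c,+}^\times$ is the group of totally positive units of $\cO_c$.

Fix $i$. Let $U=\prod U_q$ be the image of $\widehat\cO_c^\times$ in $T(\A_f)$. Put $\Lambda_q=(\cO_{F,q},\fn_q)$, and let $Z_q$ be the sum of the elements of its $T(\Q_q)$-orbit. For $q\nmid c$ put $x_q=\Lambda_q$ and $\cE_q=1$. For $q\mid c$ define a cycle and an operator by
\[x_q=\Lambda_q-\psi_i(q)\cdot[\Z_q+q\cO_{F,q}],\qquad\cE_q=q+1-\psi_i(q)T_q.\]
The operator $\cE=\prod\cE_q$ acts on $f$ by $e_{c,i}$. For a function $\lambda$ on $G_c$ with values in an abelian group $C$, put
\[z(\lambda)=\sum_{\sigma}\sum_{n\mid c}\mu(n)\psi_i(n)\,\gamma_n(\sigma)\otimes\lambda(\sigma)\in H_1(X(\C),C).\]
It is the image of $T(\Q)\backslash(\mathfrak g\times T(\A_f)/U)$ under $(z,t)\mapsto(z,t\cdot\bigotimes x_q)$, each component being weighted by $\lambda$.

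Let $q\mid c$. The sum of the translates of $x_q$ by $\cO_{F,q}^\times/\cO_{c,q}^\times$ is $\cE_q\Lambda_q$ if $q$ is inert in $F$, and $(q-1-T_q)\Lambda_q+\fq\Lambda_q+\bar\fq\Lambda_q$ if $q=\fq\bar\fq$ splits. Hence, for all $q$,
\begin{equation}\label{E:orbit}
\sum_{t\in T(\Q_q)/U_q}t\,x_q=\cE_qZ_q.
\end{equation}
It also follows that for $q\mid c$ the image of $\theta_{c,i}$ in $\Q[G_{c/q}]$ is
\begin{equation}\label{E:norm}
e_{q,i}\,\theta_{c/q,i}\quad\text{or}\quad(e_{q,i}+[\fq]+[\fq]^{-1}-2)\,\theta_{c/q,i},
\end{equation}
according as $q$ is inert or split. In both cases the derivative is multiplied by $e_{q,i}$.

\subsection{The Mazur--Tate pairing}
Let $A$ be an abelian variety over a number field $k$. Assume that the primes dividing $c$ are unramified in $k$ and of good reduction for $A$. Let $A(k)_c$ be the group of points that lie on the identity component of the N\'eron model everywhere and vanish modulo $c$. For $P\in A(k)_c$ and $Q\in A^\vee(k)$, the pull-back by $(P,Q)$ of the canonical extension of the Poincar\'e biextension is an invertible $\cO_k$-module, trivialized modulo $c$. Its class in the ray class group modulo $c$ is the Mazur--Tate pairing $\pair PQ_k$ \cite{MT83,MT87}. It is bilinear, and dual homomorphisms are adjoint for it. If $k'/k$ is unramified at $c$ and at the bad primes, then $\Nm_{k'/k}\pair PQ_{k'}=[k':k]\pair PQ_k$. The pairing $\pair{\ }{\ }_c$ of the introduction is the image of $\pair{\ }{\ }_F$ in $C_c$.

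\begin{lm}\label{L:local}
Let $A$ be the Jacobian of a curve over $k$ with a rational point, and fix a regular proper model of the curve that is smooth above $c$. Let $\fa$ and $\fb=\sum n_b(b)$ be divisors with disjoint supports whose closures have degree zero on every component of every fibre. Suppose that for each $v\mid c$ the reduction of $\fa$ is the divisor of a function $\bar g_v$. Then $\pm\pair\fa\fb_k$ is the class of the following idele $s$.
\begin{enumerate}
\item For $v\nmid c$, the valuation of $s_v$ is the intersection number $(\fa\cdot\fb)_v$.
\item For $v\mid c$, we have $s_v=\prod_bg_b(b)^{n_b}$ modulo principal units. Here $b$ runs over geometric points, and $g_b$ is a local equation of $\fa$ at the reduction $\bar b$ such that, on the special fibre, $g_b/\bar g_v$ takes the value $1$ at $\bar b$.
\end{enumerate}
\end{lm}

\begin{proof}
The identity component of the N\'eron model is the relative $\Pic^0$, and on it the Poincar\'e biextension is, up to sign, the Deligne pairing \cite[\S2]{MB85}. Our invertible module is therefore the norm of $\cO(\fa)$ along $\fb$. Its trivialization modulo $v\mid c$ is induced by the generator $1/\bar g_v$ of $\cO(\fa)$ on the special fibre. We compare the norm of the section $1$ with a local generator at each place. For $v\nmid c$ this gives (1). For $v\mid c$, the local generator $1/g_b$ agrees with $1/\bar g_v$ at $\bar b$, which gives (2).
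\end{proof}

\subsection{The auxiliary data}\label{SS:aux}
By \cite{BFH90}, there is an imaginary quadratic field $K_1$, with discriminant $-d$ and character $\eta=\prod\eta_v$, such that
\[\text{all primes dividing $2N$ split in $K_1$}\quad\text{and}\quad L(E,\eta,1)\neq0.\]
We fix it independently of $F$. Thus $d\geq7$ is odd, square-free and prime to $N$. Let $\mathbf T$ be the $\Z$-span of the monomials $h$ with $h_q=1$ for all $q$ that do not split in $K_1$.

\begin{lm}\label{L:proj}
There is a polynomial $\bh_0\in\mathbf T$ in the operators $T_q$, of degree zero as a correspondence, such that $\bh=(1+w_N)\bh_0$ acts on $J_0(N)$ as $n_0\pi_E^*\pi_{E*}$ for some integer $n_0\neq0$.
\end{lm}

\begin{proof}
Let $g$ be a newform of level dividing $N$ with $a_q(g)=a_q(f)$ for all $q\nmid N$ split in $K_1$. By the Chebotarev theorem, the Galois representations satisfy $\rho_g\oplus\rho_g\eta\simeq\rho_f\oplus\rho_f\eta$. As $\rho_f\eta$ is ramified at $d$, we get $g=f$. Moreover $a_q(f)\neq q+1=\deg T_q$. Hence some rational polynomial in these $T_q$ has degree zero and acts on cusp forms as the projector onto $f$. Now clear denominators.
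\end{proof}

Put $\Delta_1=-d$, $\Delta_2=-dD$, $K_2=\Q(\sqrt{\Delta_2})$ and $H=K_1F\subset\C$. The roots $\sqrt{\Delta_j}$ are taken in the upper half plane, so $\sqrt{\Delta_2}=\sqrt{\Delta_1}\sqrt D$. Let $R_j\subset K_j$ be the order of discriminant $\Delta_j$. The primes dividing $N$ split completely in $H$. Choose an ideal $\mathfrak N$ of $\cO_H$ above $\fn$ with $\cO_H/\mathfrak N\simeq\Z/N\Z$, and put
\[\fn_1=\overline{\mathfrak N\cap R_1},\qquad\fn_2=\mathfrak N\cap R_2.\]
The character $\chi=\eta\circ\Nm$ of $K_2$ induces to $\eta\oplus\psi_2$, which has conductor $dD$. So $\chi$ is a primitive character of $\Pic(R_2)$.

From now until the end of \S\ref{SS:GKZ} we assume that $(c,d)=1$, and we fix $i$ and a homomorphism $\lambda\colon C_c\to C$. We regard $\lambda$ as an additively written idele class character of $F$. It is trivial on $\A_\Q^\times F_\infty^\times$.

\section{Local calculations}

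This section computes the local factors that occur in both global expansions.

\subsection{The orbital sums}\label{SS:orbital}
For $u\in\Q$ put $m=u^2-D$ and $\epsilon_q(u)=\eta_q(m)$. In the basis $e_1=1$, $e_2=\sqrt D-u$ of $F$ we have
\[\bj=\begin{pmatrix}u&-m\\1&-u\end{pmatrix}.\]
For $a\in\Q_q^\times$ define $L_q(a)\in\cT_q(F)$ by
\[L_q(a)=\begin{cases}(\Z_qae_1+\Z_qe_2,\ \Z_qae_1+\Z_qNe_2)&\text{if }q\nmid d,\\
\Z_q\,qae_1+\Z_q(ae_1+e_2)&\text{if }q\mid d.\end{cases}\]
It depends exactly on the class of $a$ modulo $\Z_q^\times$ in the first case, and modulo $1+q\Z_q$ in the second. Summing over these classes, put $W_q=\sum_a\eta_q(a)L_q(a)$. For a monomial $h\in\mathbf T$ define
\[O_q(u)=(h_q\cE_qW_q,Z_q),\qquad O_q'(u)=\sum_{t\in T(\Q_q)/U_q}(h_qW_q,t\,x_q)\,\lambda(t).\]
These sums are finite, because $e_1$ and $e_2$ are not eigenvectors of $\bj$.

For odd $q\nmid N$, the cycle $Z_q$ is the sum of all $\bj$-stable vertices. Writing $\bj$ in the displayed bases, we find the following criteria. If $q\nmid Nd$ and $n\geq0$, then $L_q(q^s)$ is stable under $q^n\bj$ if and only if
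\begin{equation}\label{E:stab1}
q^nu\in\Z_q,\qquad-n\leq s\leq\ord_qm+n.
\end{equation}
If $q\mid d$, then $L_q(a)$ is stable under $\bj$ if and only if
\begin{equation}\label{E:stab2}
qa\in\Z_q,\qquad a-u\in\Z_q,\qquad a+m/a-2u\in q\Z_q.
\end{equation}

\begin{lm}\label{L:sign}
If $\epsilon_q(u)=-1$, then $O_q(u)=0$. If moreover $q$ does not split in $F$, then $2O_q'(u)=0$.
\end{lm}

\begin{proof}
The prime $q$ does not split in $K_1$, so $q\nmid2N$. The linear map $v\mapsto e_2\bar v$ preserves $Z_q$. It sends $e_1$ to $e_2$ and $e_2$ to $me_1$, hence $L_q(a)$ to $L_q(m/a)$, and so $W_q$ to $-W_q$. This proves the first claim.

Suppose that $q$ does not split in $F$. If $q$ divided $c$, then $F_q\simeq K_{1,q}$ would be the unramified quadratic extension, and $\eta_q(m)=\eta_q(\Nm e_2)=1$. So $q\nmid c$, and $T(\Q_q)/U_q$ has order at most two.
\end{proof}

\subsection{The derivative at a split prime}
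Let $\ell$ split in $F$, and suppose that $\epsilon_\ell(u)=-1$. Then $\ell$ is odd and $h_\ell=1$. Also $u\in\Z_\ell$, since otherwise $m$ is a square. For a prime $\fl\mid\ell$ of $F$, let $\delta_\fl\in\Z_\ell^\times$ be the image of $\sqrt D$ in $F_\fl=\Q_\ell$, and put
\[k=k_\fl=\ord_\ell(u-\delta_\fl),\qquad r=r_\fl=\frac{u-\delta_\fl}{u+\delta_\fl}.\]
If $\ell\nmid d$, then $k_\fl$ is odd for one of the two primes $\fl$ and zero for the other. Define
\[\xi_\fl(u)=\begin{cases}\ell^{k+1}&\text{if }\ell\mid d,\\
1&\text{if }\ell\nmid d,\ k=0,\\
\ell^{(k+1)/2}&\text{if }\ell\nmid cd,\ k>0,\\
\ell^{(\ell-1)(k+1)/2}\,r&\text{if }\ell\mid c,\ k>0,\end{cases}\]
and
\[M_\ell(u)=\sum_{\fl\mid\ell}\eta_\ell(u+\delta_\fl)\,\lambda_\fl(\xi_\fl(u))\in C.\]

\begin{prop}\label{P:deriv}
We have $O_\ell'(u)=-M_\ell(u)$.
\end{prop}

\begin{proof}
Choose $\fl$, write $\delta=\delta_\fl$, and identify $F_\ell=F_\fl\times F_{\bar\fl}$ with $\Q_\ell^2$. Then $e_1=(1,1)$, $e_2=(\delta-u,-\delta-u)$ and $\lambda(t_1,t_2)=\lambda_\fl(t_1/t_2)$.

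Suppose that $\ell\nmid d$, and take the prime $\fl$ with $k$ odd. Then $\eta_\ell(u+\delta)=1$. By \eqref{E:stab1}, the vertices of $W_\ell$ in the orbit of $\Lambda_\ell$ are
\[L_\ell(\ell^s)=(\ell^s,1)\Lambda_\ell\qquad(0\leq s\leq k),\]
with coefficients $(-1)^s$. We have $\sum(-1)^s=0$ and $\sum(-1)^ss=-(k+1)/2$. This settles the case $\ell\nmid c$.

If $\ell\mid c$, each of these vertices equals $t\Lambda_\ell$ for $\ell-1$ classes $t$. So the term $\Lambda_\ell$ of $x_\ell$ contributes $-\frac12(\ell-1)(k+1)\lambda_\fl(\ell)$. By \eqref{E:stab1} with $n=1$, the vertices of $W_\ell$ in the orbit of $\cO_{c,\ell}$ are
\[L_\ell(\ell^{-1})=[\cO_{c,\ell}],\qquad L_\ell(\ell^{k+1})=e_2[\cO_{c,\ell}],\]
with coefficients $-1$ and $1$. So the second term of $x_\ell$ contributes $-\lambda_\fl(r)$, as required.

Suppose that $\ell\mid d$. The solutions of \eqref{E:stab2} are the two classes $a=u-\delta_\fl$ with $\fl\mid\ell$. For $a=u-\delta$ we have $ae_1+e_2=(0,-2\delta)$, so $L_\ell(a)=(\ell a,1)\Lambda_\ell$. This vertex contributes $\eta_\ell(u-\delta)\lambda_\fl(\ell^{k+1})$, and $\eta_\ell(u-\delta)=-\eta_\ell(u+\delta)$.
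\end{proof}

\subsection{Comparison with the imaginary quadratic tori}
Define cycles on $\cT_q(K_1)$ and $\cT_q(K_2)$ by
\[Y_{1,q}=\sum_tt\cdot(R_{1,q},\fn_{1,q}),\qquad Y_{2,q}=\sum_t\eta_q(\Nm t)\,t\cdot(R_{2,q},\fn_{2,q}),\]
where $t$ runs over $K_{j,q}^\times/\Q_q^\times R_{j,q}^\times$. Give $K_j$ the symplectic form $\omega_j(v,v')=\Tr(\bar vv'/\sqrt{\Delta_j})$. A $\Q_q$-linear isomorphism $\varphi\colon K_{1,q}\to K_{2,q}$ then has a determinant. Put $\bj_1=\sqrt{\Delta_1}$ and $\bj_2=\varphi^{-1}\sqrt{\Delta_2}\,\varphi$, and define the \emph{invariant} $u$ of $\varphi$ by
\begin{equation}\label{E:inv}
\bj_1\bj_2+\bj_2\bj_1=2\Delta_1u.
\end{equation}

\begin{prop}\label{P:match}
If $\varphi$ has invariant $u\in\Q$, then
\[O_q(u)=\eta_q(2\det\varphi)\,(\varphi\,h_q\cE_qY_{1,q},Y_{2,q}).\]
\end{prop}

\begin{proof}
\emph{The case where $q$ splits in $K_1$.} Here $\eta_q=1$. Let $\rho\in\Z_q^\times$ be a square root of $-d$; if $q\mid N$, take the one determined by $\mathfrak N$. The pairs $(\bj_1/\rho,\bj_2/\rho)$ and $(\mathrm{diag}(1,-1),\bj)$ have the same squares and the same anticommutator. As $u^2\neq D$, each generates the full matrix algebra. So some isomorphism $K_{1,q}\simeq F_q$ carries the first pair to the second. It identifies $R_{1,q}$ with the ring of integral diagonal matrices, and $\varphi^{-1}R_{2,q}\varphi$ with $\cO_{F,q}$. By our choice of $\fn_1$ and $\fn_2$, it carries $Y_{1,q}$ to $W_q$ and $\varphi^{-1}Y_{2,q}$ to $Z_q$. This proves the claim.

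In the other two cases $q\nmid2N$ and $h_q=1$. We can write $\bj_2v=u\bj_1v+\beta\bar v$ with $\beta\in K_{1,q}$. Squaring gives $\Nm\beta=dm$, so $\eta_q(m)=1$. The cycle $Y=\eta_q(\det\varphi)\varphi^{-1}Y_{2,q}$ is supported on the vertices $\Z_qv+\Z_q\bj_2v$. The coefficient of such a vertex is $\eta_q(Q(v))$, where
\[Q(v)=\tfrac12\omega_1(v,\bj_2v)=u\Nm v+\tfrac12\Tr(\beta\bar v^2/\sqrt{\Delta_1}).\]

\emph{The case where $q$ is inert in $K_1$.} Here $\eta_q(2)=1$, and it suffices to treat the operators $1$ and $T_q$ in place of $\cE_q$. For $n=0,1$ let $Z^{(n)}$ and $Y^{(n)}$ be the sums of all vertices stable under $q^n\bj$ and $q^n\bj_2$ respectively. Put $\iota_n=1$ if $q^nu\in\Z_q$, and $\iota_n=0$ otherwise. Counting neighbours, we find
\[T_qZ^{(0)}=Z^{(1)}+\psi_2(q)Z^{(0)},\qquad T_qY^{(0)}=Y^{(1)}-\psi_2(q)Y^{(0)}.\]
As $\ord_qm$ is even, \eqref{E:stab1} gives $(W_q,Z^{(n)})=(-1)^n\iota_n$.

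The cycle $Y_{1,q}$ is the single vertex $R_{1,q}$. It is stable under $q^n\bj_2$ exactly when $q^nu$ and $q^n\beta$ are integral, so $(Y_{1,q},Y^{(n)})=\iota_n$. Since $Q(v)$ generates the determinant of $\Z_qv+\Z_q\bj_2v$, the cycle $Y$ is $Y^{(0)}$ with the sign changed at the vertices of odd distance from $R_{1,q}$. Therefore
\begin{align*}
(Y_{1,q},Y)&=\iota_0=(W_q,Z_q),\\
(T_qY_{1,q},Y)&=-\iota_1+\psi_2(q)\iota_0=(T_qW_q,Z_q).
\end{align*}

\emph{The case $q\mid d$.} Here $\cE_q=1$. Put $\varpi=\sqrt{\Delta_1}$ and $\beta/\varpi=b_0+b_1\varpi$, so that $m=b_0^2+db_1^2$ and
\[Q(x+y\varpi)=(u+b_0)x^2+2db_1xy+d(u-b_0)y^2.\]
The cycle $Y_{1,q}$ is the sum of the vertices $R_{1,q}$ and $\varpi R_{1,q}$. The first occurs in $Y$ exactly when this binary form is integral and primitive, and its coefficient is then $\eta_q$ of any unit value of the form. The second is governed in the same way by the form with $(b_0,b_1)$ replaced by $(-b_0,-b_1)$. We must show that $(W_q,Z_q)=\eta_q(2)(Y_{1,q},Y)$, where the left side is the sum of $\eta_q(a)$ over the solutions of \eqref{E:stab2}.

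Suppose that $u\notin\Z_q$. Then $\ord_qb_1\geq\ord_qu$, and after a change of sign we may assume that $b_0\in-u(1+q\Z_q)$. The second form is not integral. The first is integral exactly when $\ord_qu=-1$, because $u+b_0=(D+db_1^2)/(u-b_0)$. In that case it takes the unit value $d(u-b_0)$, and since $\eta_q(d)=1$ we get $(Y_{1,q},Y)=\eta_q(2u)$. On the other side, \eqref{E:stab2} has the single solution $a=u$ if $\ord_qu=-1$, and none otherwise. The two sides agree.

Suppose that $u\in\Z_q$. Then $b_0,b_1\in\Z_q$ and $b_0^2\equiv m$ modulo $q$. In terms of Legendre symbols,
\[(Y_{1,q},Y)=\Big(\frac{u+b_0}q\Big)+\Big(\frac{u-b_0}q\Big).\]
\begin{itemize}
\item Let $q\nmid m$. The solutions $a$ are the roots of $a^2-2ua+m$ modulo $q$. They satisfy $(a+b_0)^2\equiv2a(u+b_0)$ and $(a-b_0)^2\equiv2a(u-b_0)$. Note also that $(u+b_0)(u-b_0)\equiv D$. If $D$ is a non-residue, there is no root and the two symbols cancel. If $D$ is a non-zero residue, there are two roots, and each symbol equals $\eta_q(2a)$ for either root. If $q\mid D$, the only root is $u$, and the two symbols are $\eta_q(2u)$ and $0$.
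\item Let $q\mid m$ and $q\nmid u$. The solutions are $2u$ and $m/2u$, which give $2\eta_q(2u)$. The two symbols add up to $2\eta_q(u)$.
\item Let $q\mid m$ and $q\mid u$. Then \eqref{E:stab2} says that $a$ and $m/a$ lie in $q\Z_q$. This condition is invariant under $\Z_q^\times$, so the sum is zero. Both symbols vanish too.\qedhere
\end{itemize}
\end{proof}

\section{Intersection with the twisted winding cycle}

In this section we expand an intersection number on $X(\C)$ in terms of the orbital sums. Put
\[\bw=\sum_{a\in(\Z/d\Z)^\times}\eta(a)\{-a/d,\infty\}.\]
The cusps $a/d$ are all equivalent, so $\bw\in H_1(X(\C),\Z)$. By Birch's formula, the integral of $2\pi\sqrt{-1}f(z)\,dz$ over $\bw$ is $\pm\sqrt{-d}\,L(E,\eta,1)$. Let $\mathcal V$ be the covolume of the period lattice of $\omega_E$. Two cycles on $E(\C)$ with periods $a$ and $b$ have intersection number $\operatorname{Im}(\bar ab)/\mathcal V$. Hence, for every $\gamma\in H_1(X(\C),\Z)$,
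\begin{equation}\label{E:varrho}
\pi_{E*}\bw\cdot\pi_{E*}\gamma=\varrho\,[\gamma],\qquad\varrho=\pm\frac{m_E^2\sqrt d\,L(E,\eta,1)\,\Omega}{\mathcal V}.
\end{equation}
In particular $\varrho\in\Q^\times$, and $\varrho\,\theta_{c,i}\in\Z[G_c]$ for every $c$.

Let $S_\ell$ be the set of $u\in\Q$ with $u^2<D$ such that $\ell$ is the only prime with $\epsilon_\ell(u)=-1$. For a monomial $h\in\mathbf T$ put
\[\Xi(h)=\sum_{\ell\text{ split in }F}\ \sum_{u\in S_\ell}M_\ell(u)\prod_{q\neq\ell}O_q(u)\in C,\]
and extend $\Xi$ linearly to $\mathbf T$. The sum is finite, since the $u$ that contribute have bounded denominators.

\begin{prop}\label{P:analytic}
For $h\in\mathbf T$ we have $h\bw\cdot z(1)=0$ and
\[2\,h\bw\cdot z(\lambda)=\pm4\,\Xi(h).\]
\end{prop}

\begin{proof}
We may assume that $h$ is a monomial. Let $S\simeq\mathbf G_m$ be the diagonal torus of $\mathrm{PGL}_2$. With the standard basis of $\Q^2$ as $e_1,e_2$, the formulas of \S\ref{SS:orbital} define $L(a)\in\cT(\Q^2)$ for each finite idele $a$. Orient both halves of the imaginary axis from $0$ to $\infty$. Over $L(a)$, give the upper half the weight $\eta(a)$ and the lower half the weight $-\eta(a)$. The quotient of this chain by $S(\Q)$ maps to $\bw$. Indeed, if $a$ is an integer prime to $d$, placed at the primes dividing $d$, then $L(a)$ is the image of the standard pair of lattices under $\left(\begin{smallmatrix}d&a\\0&1\end{smallmatrix}\right)$.

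The intersection number is thus a sum over the classes of isomorphisms $F\to\Q^2$ modulo scalars and modulo $S(\Q)\times T(\Q)$. This group acts freely. Each class contains, for a unique $u\in\Q$, the isomorphism that takes $1,\sqrt D-u$ to the standard basis. The geodesic $\mathfrak g$ then runs from $u-\sqrt D$ to $u+\sqrt D$. It meets the imaginary axis exactly when $u^2<D$, once in each half plane. The two points have opposite signs and opposite weights, and these signs do not depend on $u$. Hence
\[h\bw\cdot z(\lambda)=\pm2\sum_{u^2<D}\ \sum_{t\in T(\A_f)/U}\lambda(t)\prod_q(h_qW_q,t_qx_q).\]
Since $\lambda(t)=\sum_\ell\lambda(t_\ell)$, equation \eqref{E:orbit} turns this into
\[h\bw\cdot z(\lambda)=\pm2\sum_{u^2<D}\sum_\ell O_\ell'(u)\prod_{q\neq\ell}O_q(u).\]
In the same way $h\bw\cdot z(1)=\pm2\sum_{u^2<D}\prod_qO_q(u)$.

If $u^2<D$, the product formula gives $\prod_q\epsilon_q(u)=-1$. By Lemma \ref{L:sign} we have $\prod_qO_q(u)=0$, and the term indexed by $(u,\ell)$ vanishes unless $u\in S_\ell$. It is killed by $2$ unless $\ell$ splits in $F$. Proposition \ref{P:deriv} evaluates the remaining terms.
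\end{proof}

\section{The pairing of two Heegner divisors}

In this section we show that the same sum $\Xi$ computes a Mazur--Tate pairing on $J_0(N)$ over $H$.

\subsection{Heegner divisors}\label{SS:Heegner}
An element $(\Lambda,\Lambda')$ of $\cT(K_j)$ defines the point $(\C/\Lambda'\to\C/\Lambda)$ of $X$. The cycle $\bigotimes_qY_{j,q}$ is invariant under $K_j^\times$, and its quotient is the Heegner divisor
\[Y_1=\sum_{\mathfrak c\in\Pic(R_1)}(\C/\fn_1\mathfrak c\to\C/\mathfrak c),\qquad
Y_2=\sum_{\mathfrak c\in\Pic(R_2)}\chi(\mathfrak c)\,(\C/\fn_2\mathfrak c\to\C/\mathfrak c).\]
Put $y_j=\pi_{E*}Y_j\in E(H)$ and
\[\fa=\cE\bh Y_i,\qquad\fb=\bh Y_{3-i}.\]
Since $\bh$ kills the divisor $(\infty)$, the classes of $\fa$ and $\fb$ in $J_0(N)$ are
\begin{equation}\label{E:classes}
[\fa]=e_{c,i}\,n_0\,\pi_E^*y_i,\qquad[\fb]=n_0\,\pi_E^*y_{3-i}.
\end{equation}
The elliptic curves occurring in $\fa$ and $\fb$ have automorphism group $\{1,-1\}$. Indeed, if $K_2$ has further roots of unity, then the conductor $(d,D)$ of $R_2$ exceeds $1$, and our operators do not change lattices at $d$.

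\begin{lm}\label{L:hyp}
The divisors $\fa$ and $\fb$ satisfy the hypotheses of Lemma \ref{L:local} over $H$, with $\bar g_v=1$ for all $v\mid c$.
\end{lm}

\begin{proof}
Complex conjugation takes $Y_j$ to $w_NY_j$; for $j=2$ this uses $\chi(\fn_2)=\eta(N)=1$. The group $\Gal(\overline\Q/K_j)$ acts on $Y_j$ through $\psi_j$. Hence $\Gal(\overline\Q/\Q)$ acts on $\bh Y_j$ through $\psi_j$. The supports of $\fa$ and $\fb$ are disjoint, as $K_1\neq K_2$.

For $q\mid c$ write $\fa=\cE_q\fa'$, where $\fa'$ is formed with the other factors of $\cE$. The Frobenius $\mathrm{Fr}$ acts on the reduction of $\fa'$ by $\psi_i(q)$, and $T_q=\mathrm{Fr}+q\,\mathrm{Fr}^{-1}$ on divisors modulo $q$. So $\fa$ reduces to the zero divisor.

Take a desingularization of the usual model of $X$ over $\Z$. It stays regular over $\cO_H$, and its fibres away from $N$ are smooth and irreducible. At a place above $q\mid N$ the points of $\cE\bh_0Y_j$ and $\bh_0Y_j$ have ordinary reduction, and the $q$-parts of their level structures are either all \'etale or all multiplicative. So they reduce into the smooth locus of a single component (cf.\ \cite[III.3]{GZ86}). These divisors have degree zero, and the same applies to their images under $w_N$.
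\end{proof}

\subsection{Canonical lifts}
Let $\ell$ be odd and let $K/\Q_\ell$ be a quadratic field extension. Let $\breve\cO$ be the ring of integers of the completed maximal unramified extension of $K$. Let $\mathcal D$ be the deformation space over $\breve\cO$ of the reduction of a Lubin--Tate $\cO_K$-module, and let $o\in\mathcal D(\breve\cO)$ be the canonical lift. Let $\mathbb B_\ell\supset K$ be the endomorphism algebra of the reduction. Write its elements as $\beta=\beta_0+\beta_1$, with $\beta_0\in K$ and $\beta_1$ orthogonal to $K$. The units of its maximal order act on $\mathcal D$.

\begin{lm}\label{L:lift}
Let $\beta$ be such a unit with $\beta_1\neq0$, and put $k=\ord_\ell\Nm\beta_1$.
\begin{enumerate}
\item The intersection multiplicity of $o$ and $\beta o$ is $(k+1)/2$ if $K$ is unramified, and $k+1$ if $K$ is ramified.
\item Let $K$ be unramified, and let $\mathcal Q$ be the divisor of the $\ell+1$ quasi-canonical lifts of level one. Then $(\ell+1)o-\mathcal Q$ has an equation $g$ that restricts to $1$ on the special fibre. Modulo sign and principal units,
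\[g(\beta o)=\ell^{(\ell-1)(k+1)/2}\cdot\frac{-\Nm\beta_1}{\Nm\beta_0}.\]
\end{enumerate}
\end{lm}

\begin{proof}
Let $\varpi$ be a uniformizer of $K$. By \cite[\S3]{Gro86}, the endomorphism ring of $o$ modulo $\varpi^n$ is $\cO_K+\varpi^{n-1}\cO_{\mathbb B_\ell}$. We have $\cO_{\mathbb B_\ell}=\cO_K+\cO_K\Pi$ with $\Pi$ orthogonal to $K$. Here $\Pi^2=\ell$ if $K$ is unramified, and $\Pi$ is a unit if $K$ is ramified. This gives (1).

For (2) we use the following facts from \cite[\S\S23, 25]{GH94}; see also \cite[\S5]{Gro86}. There is a coordinate $z$ on $\mathcal D$ with $z(o)=0$ in which the period map is $\tau=\Phi_1/\Phi_0$, with
\[\Phi_0(z)=1+z^{\ell+1}/\ell+\cdots,\qquad\Phi_1(z)=z\,(1+\cdots).\]
The omitted terms have positive valuation on the disc $\ord_\ell z\geq1/(\ell+1)$, and $\mathcal Q$ is the divisor of $\Phi_0$ on that disc. The period map is equivariant for the fractional linear action in which $\beta_0+b\Pi$ has the matrix
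\[\begin{pmatrix}\bar\beta_0&\ell b\\\bar b&\beta_0\end{pmatrix}.\]
(Other conventions conjugate the entries or invert $\beta$; this does not affect what follows.)

The monic polynomial $P(z)$ defining $\mathcal Q$ is thus Eisenstein, with $P(0)\equiv\ell$ modulo $\ell^2$. Take $g=z^{\ell+1}/P(z)$. At the point $\beta o$ we have $z\in\ell\breve\cO$. So modulo principal units $P(z)=\ell$ and $z=\tau=\ell b/\beta_0$, where $\beta_1=b\Pi$. Now $\tau$ lies in $K$ and has valuation $(k+1)/2$. Hence $\tau^{\ell+1}=\ell^{(\ell-1)(k+1)/2}\,\Nm\tau$ modulo principal units. Finally $\Nm\tau/\ell=\ell\,\Nm b/\Nm\beta_0=-\Nm\beta_1/\Nm\beta_0$.
\end{proof}

\subsection{The explicit formula for the pairing}

\begin{prop}\label{P:geometric}
We have $2\lambda(\Nm_{H/F}\pair\fa\fb_H)=\pm4\,\Xi(\bh^2)$.
\end{prop}

\begin{proof}
Let $s$ be the idele of Lemma \ref{L:local}, and let $v$ be a place of $H$ above $\ell$. If $\ell$ splits in $K_1$ or $K_2$, then no point of $\fa$ meets a point of $\fb$ modulo $v$, since an ordinary elliptic curve has only one CM field. Such a place contributes nothing. This covers the primes $\ell\mid c$ that are inert in $F$. If $\ell\nmid c$ does not split in $F$, then $2\lambda$ is trivial on $F_\ell^\times$.

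We may therefore assume that $\ell$ splits in $F$ and not in $K_1$. Then $\ell\nmid2ND$, and each $\fl\mid\ell$ has a single place $v$ above it. Write $\delta=\delta_\fl$. Expand the operators $\bh$ in $\fa$ and $\fb$ into monomials $h'$ and $h''$. We will show that the pair $(h',h'')$ contributes
\begin{equation}\label{E:claim}
2\sum_{u\in S_\ell}\eta_\ell(u+\delta)\,\lambda_\fl(\xi_\fl(u))\prod_{q\neq\ell}O_q(u)
\end{equation}
to $\lambda_\fl(\Nm s_v)$, where $O_q$ is formed with $h=h'h''$. This will prove the proposition.

\emph{Step 1: reduction to deformation spaces.} Extend $v$ to $\overline\Q$. Both $K_{1,\ell}$ and $K_{2,\ell}$ are then identified with $K=H_v$, and $\sqrt{\Delta_2}=\delta\sqrt{\Delta_1}$. Let $\fa'$ be formed like $\fa$, but without the factor $\cE_\ell$. The points of $\fa'$ and $\fb$ are supersingular modulo $v$, and their formal groups are Lubin--Tate $\cO_K$-modules.

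Let $b$ be a point of $\fb$. The completion of $X$ at $\bar b$ is the quotient of the deformation space of $\bar b$ by $\mathrm{Aut}(\bar b)/\{1,-1\}$. So the pull-back of a point $x$ of $\fa'$ is a sum of sections, one for each isomorphism $\varphi\colon\bar x\to\bar b$ up to sign.

If $\ell\mid c$, then $\fa=(\ell+1)\fa'-T_\ell(\fa'^\sigma)$ for a Frobenius element $\sigma$, because $\psi_i(\ell)=1$. The Verschiebung identifies the reductions of the $\ell+1$ points of $T_\ell(x^\sigma)$ with $\bar x$. As deformations of $\bar x$, they are the quasi-canonical lifts of level one for which $x$ is the canonical lift.

Consequently $s_v$ is a product over triples $(x,b,\varphi)$, with exponents the coefficients of $x$ and $b$. The factor of a triple is given by Lemma \ref{L:lift}(1) if $\ell\nmid c$, and by Lemma \ref{L:lift}(2) if $\ell\mid c$. These factors do not change when $\beta$ is inverted, so the computation is the same for $i=1$ and $i=2$.

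\emph{Step 2: unfolding.} Let $A_j$ be the elliptic curve over $\overline\Q$ with $A_j(\C)=\C/R_j$. Its rational Tate modules are the $K_{j,q}$, and the Weil pairing is $\omega_j$ up to a sign independent of $j$. Let $\mathcal H$ be the set of quasi-isogenies $\bar A_1\to\bar A_2$ modulo $\Q^\times$. Take the points defined by $\Lambda_1\in\cT(K_1)$ and $\Lambda_2\in\cT(K_2)$. An isomorphism between their reductions, up to sign, is an element $\varphi\in\mathcal H$ satisfying two conditions. First, $\varphi\Lambda_{1,q}=\Lambda_{2,q}$ for all $q\neq\ell$. Second, the induced quasi-isogeny has degree of even $\ell$-adic valuation.

The group $K_1^\times/\Q^\times\times K_2^\times/\Q^\times$ acts freely on the pairs $(\Lambda_1,\Lambda_2)$ that occur, by \S\ref{SS:Heegner}. It acts freely on $\mathcal H$, as $K_1\neq K_2$. We may thus sum first over $\varphi\in K_2^\times\backslash\mathcal H/K_1^\times$ and then over all pairs $(\Lambda_1,\Lambda_2)$.

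Define $u\in\Q$ by \eqref{E:inv} in $\mathbb B=\mathrm{End}(\bar A_1)\otimes\Q$. The element $\bj_2-u\bj_1$ anticommutes with $\bj_1$ and has square $dm$. So $\mathbb B$ is the quaternion algebra $(-d,m)$. As $\mathbb B$ is ramified exactly at $\ell$ and $\infty$, this says that $u\in S_\ell$. By the Skolem--Noether theorem, every $u\in S_\ell$ comes from exactly one double coset.

Fix $\varphi$. For $q\neq\ell$ its determinant on the Tate modules is $\deg\varphi$. By Proposition \ref{P:match} and the product formula, the sum of the coefficients over the components of $(\Lambda_1,\Lambda_2)$ away from $\ell$ is
\begin{equation}\label{E:away}
\prod_{q\neq\ell}(\varphi\,h_q\cE_qY_{1,q},Y_{2,q})=\eta_\ell(2\deg\varphi)\prod_{q\neq\ell}O_q(u).
\end{equation}

\emph{Step 3: the component at $\ell$.} By the uniqueness of the canonical lift, there is an $\cO_K$-linear isomorphism $\alpha\colon A_1[\ell^\infty]\to A_2[\ell^\infty]$ over the ring of integers of $\C_\ell$. On Tate modules it is multiplication by an element of $K^\times$. Since $\omega_2=\omega_1/\delta$, we have $\deg\alpha\in\delta^{-1}\Nm K^\times$. Write $\varphi=\bar\alpha\beta$ with $\beta=\beta_0+\beta_1\in\mathbb B_\ell$. Then $\bj_2=\delta\beta^{-1}\bj_1\beta$, whence $u=\delta(\Nm\beta_0-\Nm\beta_1)/\Nm\beta$. That is,
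\[u+\delta=2\delta\,\frac{\Nm\beta_0}{\Nm\beta},\qquad u-\delta=-2\delta\,\frac{\Nm\beta_1}{\Nm\beta}.\]
It follows that
\[\eta_\ell(2\deg\varphi)=\eta_\ell(u+\delta),\qquad k_\fl=\ord_\ell\frac{\Nm\beta_1}{\Nm\beta},\qquad r_\fl=\frac{-\Nm\beta_1}{\Nm\beta_0}.\]
The last two quantities are unchanged when $\beta$ is multiplied on either side by $K^\times$, as we do to make it a unit.

If $\ell\nmid d$, there is one choice of $(\Lambda_{1,\ell},\Lambda_{2,\ell})$. It meets the parity condition exactly when $\ord_\ell\Nm\beta$ is even, that is, when $k_\fl>0$. By Lemma \ref{L:lift} its factor in $s_v$ is $\xi_\fl(u)$, up to sign. The norm of this factor is $\xi_\fl(u)^2$.

If $\ell\mid d$, there are four choices. All have coefficient $1$, as $\eta_\ell$ is trivial on $\Nm K^\times$, and two of them meet the parity condition. Each of the two gives a factor whose norm has valuation $k_\fl+1$.

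In both cases we obtain $2\lambda_\fl(\xi_\fl(u))$. Together with \eqref{E:away}, this proves \eqref{E:claim}.
\end{proof}

\section{Derivatives of theta elements and the leading term formula}

\subsection{A formula of Gross--Kohnen--Zagier type}\label{SS:GKZ}
Put $n_1=n_0^2\deg\pi_E$, so that $\bh^2$ acts on $J_0(N)$ as $n_1\pi_E^*\pi_{E*}$.

\begin{thm}\label{T:GKZ}
Suppose that $(c,d)=1$. Then $\theta_{c,i}$ has augmentation zero, and in $C_c$ we have
\[\partial(2n_1\varrho\,\theta_{c,i})=\pm2\,\Nm_{H/F}\pair{e_{c,i}n_0\pi_E^*y_i}{n_0\pi_E^*y_{3-i}}_H.\]
\end{thm}

\begin{proof}
By \eqref{E:varrho}, we have $\bh^2\bw\cdot\gamma=n_1\varrho[\gamma]$ for every $\gamma$. Apply Propositions \ref{P:analytic} and \ref{P:geometric} with $h=\bh^2$ and with $\lambda$ the identity of $C_c$, and use \eqref{E:classes}.
\end{proof}

\subsection{Proof of Theorem A}
We use the Gross--Zagier formula \cite{GZ86} in the form \cite[Theorem 1.1]{CST14}, which allows primitive ring class characters. Since $4\pi^2m_E^2(f,f)=\mathcal V\deg\pi_E$, it reads
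\begin{equation}\label{E:GZ}
L'(E_j,1)\,L(E,\eta,1)=\frac{4\mathcal V\,\hat h(y_j)}{m_E^2\sqrt{|\Delta_j|}}\qquad(j=1,2).
\end{equation}
Let $\bar y_j$ be the complex conjugate of $y_j$. Then $y_j+\bar y_j\in E_j(\Q)$. The point $y_j-\bar y_j$ is a rational point of the twist of $E$ by $\eta$, so it is torsion by Kolyvagin's theorem \cite{Kol90}. By Mazur's theorem \cite{Maz77}, the rational torsion of every twist is killed by $2520$. Put $n_2=5040\cdot\Tam(E/\Q)$.

Assume first that $(c,d)=1$. If $L'(E_j,1)=0$ for some $j$, then $n_2y_j=0$ by \eqref{E:GZ}. Theorem \ref{T:GKZ} then gives $\partial(2n_1n_2^2\varrho\,\theta_{c,i})=0$.

Otherwise both groups $E_j(\Q)$ have rank one \cite{Kol90}, and $n_2y_j=a_jP_j$ with integers $a_j$ divisible by $\Tam(E/\Q)$. Multiply the formula of Theorem \ref{T:GKZ} by $n_2^2$. Using adjointness and $[H:F]=2$, we obtain
\begin{equation}\label{E:main}
\partial(B_0\theta_{c,i})=\pair{B_0\kappa\,e_{c,i}P_i}{P_{3-i}}_c,\qquad B_0=2n_1n_2^2\varrho,\quad\kappa=\pm\frac{2a_1a_2}{n_2^2\varrho}.
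\end{equation}
The product of the two formulas \eqref{E:GZ} is
\[L'(E_1,1)L'(E_2,1)\,L(E,\eta,1)^2=\frac{16\,\mathcal V^2a_1^2a_2^2\,\hat h(P_1)\hat h(P_2)}{m_E^4\,n_2^4\,d\sqrt D}.\]
With the value of $\varrho$ in \eqref{E:varrho}, this is the stated formula for $\kappa^2$.

For general $c$ put $c_0=c/(c,d)$ and $n_3=\prod_{q\mid d}(q^2-1)$. By \eqref{E:norm}, the element $\theta_{c,i}$ has augmentation zero, and the identities just proved for $c_0$ imply those for $c$ after projection to $C_{c_0}$. The kernel of $C_c\to C_{c_0}$ is killed by $n_3$. So the theorem holds for any positive integer $B$ in $n_3B_0\Z\cap n_2\Z$. None of $d$, $\varrho$, $n_1$, $n_2$ depends on $F$ or $c$.\qed

\subsection{The regulator}\label{SS:reg}
Assume that both analytic ranks are one. Let $I$ be the augmentation ideal of $\Z[1/B][G_c]$. The integers $2$, $\Tam(E/F)$ and $\#E(F)_{\rm tor}$ are units in $\Z[1/B]$, and $\partial$ identifies $I/I^2$ with $C_c[1/B]$. Choose equally oriented bases $(Q_j)$ of $E(F)_c$ and $(Q_j')$ of $E(F)$ modulo torsion. By definition,
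\[\Reg_c=\frac{\det(\pair{Q_j}{Q'_{j'}}_c)}{\#E(F)_{c,\rm tor}\cdot\#E(F)_{\rm tor}}\in I^2/I^3.\]

\begin{proof}[Proof of Corollary B]
Put $t=\Tam(E/\Q)$ and $\nu=[E(F):\Z P_1+\Z P_2]$. We have $\#E(\cO_F/c\cO_F)=e_{c,1}e_{c,2}$, so $E(F)_c$ has index $e_{c,1}e_{c,2}\Tam(E/F)/J_c$ in $E(F)$. The points $te_{c,j}P_j$ therefore span a subgroup of index $t^2\nu J_c/\Tam(E/F)$ in $E(F)_c$. By multilinearity,
\[\det(\pair{te_{c,j}P_j}{P_{j'}}_c)=\frac{t^2\nu^2J_c}{\Tam(E/F)}\,\Reg_c.\]
The diagonal entries of this matrix are fixed by the conjugation of $F$, which acts on $C_c$ by $-1$. So they vanish in $C_c[1/B]$. By Theorem A, the other two entries multiplied by $\kappa/t$ are the classes of $\theta_{c,1}$ and $\theta_{c,2}$ in $I/I^2$. Since $*$ acts on $I/I^2$ by $-1$, the determinant multiplied by $\kappa^2/t^2$ is the class of $\theta_{c,1}\theta_{c,2}^*$. Now apply \eqref{E:sha}.
\end{proof}

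\subsection{Non-vanishing}
We keep the assumption and the notation of \S\ref{SS:reg}.

\begin{prop}\label{P:nonzero}
Let $p$ be a prime dividing none of $B$, $B\kappa$ and the class number of $F$. Assume that $\Gal(\Q(E[p])/\Q)=\mathrm{GL}_2(\FF_p)$. Then for a set of primes $q$ of positive density, $\partial(B\theta_{q,1})$ is non-zero in $C_q/pC_q$.
\end{prop}

\begin{proof}
We have $p>7$, since $n_2\mid B$. Let $\varepsilon$ be a fundamental unit of $F$. The points $P_1,P_2$ are independent in $E(F)/pE(F)$. By Kummer theory \cite{Rib79}, the Galois group of $F(E[p],\frac1pP_1,\frac1pP_2)$ over $F(\mu_p)$ is $E[p]^2\rtimes\mathrm{SL}_2(\FF_p)$. This group is perfect, so the field is linearly disjoint from $F(\mu_p,\varepsilon^{1/p})$ over $F(\mu_p)$.

Choose an automorphism $\sigma$ that fixes $F(\mu_p,\varepsilon^{1/p})$, acts on $E[p]$ as a non-trivial unipotent element, and satisfies $(\sigma-1)\frac1pP_j\notin(\sigma-1)E[p]$ for $j=1,2$. Let $q=\fq\bar\fq$ be a prime not dividing $pN$ whose Frobenius at $\fq$ is $\sigma$. Then $q\equiv1$ modulo $p$, and $\varepsilon$ is a $p$-th power modulo $\fq$. So there is a character $\lambda\colon C_q\to\Z/p\Z$ ramified at $\fq$. The $p$-part of $E(\FF_q)$ is cyclic and non-trivial, and the reduction of each $P_j$ generates $E(\FF_q)/pE(\FF_q)$.

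Apply Lemma \ref{L:local} on $E$ to $\fa=e_{q,1}((tP_1)-(0))$ and $\fb=((n+1)tP_2)-(ntP_2)$. Here $n$ is chosen so that the supports are disjoint modulo $\fq$ and $\bar\fq$, which excludes at most six classes modulo $p$. The places away from $q$ contribute nothing to $\lambda\pair\fa\fb_q$, because $p\mid e_{q,1}$. Modulo $p$-th powers, $s_\fq$ is the Tate pairing of the reductions of $(e_{q,1}/p)tP_1$ and $tP_2$. It is not a $p$-th power, by \cite{FR94}. At $\bar\fq$ both the reduction of $P_2$ and the character $\lambda$ change sign. Hence $\lambda\pair\fa\fb_q=\pm2\lambda_\fq(s_\fq)\neq0$, and Theorem A gives the result.
\end{proof}

\end{document}
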